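\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Point Sets with Only Small Triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For a finite set $S\subseteq\mathbb{R}^d$ in general position, a \emph{$k$-hole} is a set of $k$ points of $S$ in convex position whose convex hull contains no further point of~$S$. A triangulation of $S$ is a face-to-face decomposition of its convex hull into $(d+1)$-holes. In 1990, Edelsbrunner, Preparata, and West asked how large a triangulation can be guaranteed for every set of $n$ points in~$\mathbb{R}^3$. The known lower bound is linear. The best previous upper bound, by Brass (2005), is $O(n^{5/3})$, and in $\mathbb{R}^d$ its exponent grows like~$d/2$.

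We show that the answer is linear up to a polylogarithmic factor, in every dimension: with high probability, \emph{all} triangulations of $n$ random points in the $d$-dimensional cube have $O(n\log^{d^2+d}n)$ simplices.

In $\mathbb{R}^3$, we also construct $n$ points that span only $O(n\log^2 n)$ pairwise interior-disjoint holes, whether or not these belong to a common triangulation.
\end{abstract}

\section{Introduction}

A finite set $S\subseteq\mathbb{R}^d$ is \emph{in general position} if every hyperplane contains at most $d$ of its points. For $k\ge d+1$, a \emph{$k$-hole} of $S$ is a set $X$ of $k$ points of $S$ in convex position with $\conv(X)\cap S=X$. The study of holes grew out of the Erd\H{o}s--Szekeres theorem~\cite{ES35}. In the plane, 10 points force a 5-hole~\cite{Har78}, and 7-holes can be avoided altogether~\cite{Hor83}. Nicol\'as~\cite{Nic07} and Gerken~\cite{Ger08} proved that large sets contain 6-holes, and Heule and Scheucher~\cite{HS24} showed that 30 points suffice. In $\mathbb{R}^d$, every large set contains a $(2d+1)$-hole, as shown by Valtr~\cite{Val92}.

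Once holes are known to exist, one wants to know how many of them fit next to each other. Hosono and Urabe~\cite{HU01} and B\'ar\'any and K\'arolyi~\cite{BK01} raised this question for planar holes with disjoint convex hulls. It is also studied for \emph{interior-disjoint} holes, whose convex hulls may touch but have no interior point in common. Scheucher~\cite{Sch20} determined that 17 points force two disjoint 5-holes and that 15 points force two interior-disjoint ones, and he derived bounds for many disjoint holes. In all these planar problems only constants are at stake, because by Euler's formula $n$ points span fewer than $2n$ interior-disjoint triangles.

From dimension three on, even the order of magnitude has been unknown, and this already for simplices. Some sets of $n$ points in $\mathbb{R}^3$ have triangulations with quadratically many tetrahedra, and different triangulations of the same set can have very different sizes. Edelsbrunner, Preparata, and West~\cite{EPW90} asked, for $d=3$, for the value
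\[
t_d(n):=\min_{S}\ \max_{\mathcal{T}}\ |\mathcal{T}|,
\]
where $S$ ranges over the sets of $n$ points in general position in $\mathbb{R}^d$, $\mathcal{T}$ ranges over the triangulations of $S$, and $|\mathcal{T}|$ is the number of $d$-simplices. The question is among the open problems in the book of Brass, Moser, and Pach~\cite{BMP05}. It is also closely tied to the existence of monochromatic holes in colored point sets~\cite{AFHHU14}.

\medskip

In Sections~\ref{sec:triang} and~\ref{sec:holes}, we review the earlier bounds and state our results. The main one is that $t_d(n)$ exceeds $n$ by at most a polylogarithmic factor for every fixed~$d$ (Theorem~\ref{thm:random}). For $d=3$ we obtain a sharper bound, which covers arbitrary families of interior-disjoint holes (Theorem~\ref{thm:space}). The first proof shows that a large triangulation forces a long chain of simplices of very small volume, and that random points contain no such chain (Section~\ref{sec:chains}). The second proof is independent of the first and analyzes a point set defined by binary digits (Section~\ref{sec:binary}). In the Final Remarks (Section~\ref{sec:final}) we discuss the gaps that remain.

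\section{Triangulations}
\label{sec:triang}

A \emph{triangulation} of $S$ is a geometric simplicial complex with vertex set $S$ and union $\conv(S)$. We identify it with its set of $d$-simplices. The dimension $d\ge3$ is fixed throughout.

Edelsbrunner, Preparata, and West~\cite{EPW90} proved $t_3(n)\le\frac{7}{15}n^2+O(n)$. The first subquadratic bound is due to Brass~\cite{Bra05}, who used perturbed lattices and a volume count to show
\[
t_d(n)=O\bigl(n^{1/d+\lceil d/2\rceil (d-1)/d}\bigr).
\]
To our knowledge, this has remained the best upper bound. From below, Aichholzer, Fabila-Monroy, Hackl, Huemer, and Urrutia~\cite{AFHHU14} proved $t_d(n)\ge dn+\Omega(\log n)$. Table~\ref{tab:bounds} compares these bounds with ours.

\begin{table}[htb]
\def\arraystretch{1.3}
\centering
\begin{tabular}{r|llll}
 & $d=3$ & $d=4$ & $d=5$ & $d=6$\\
\hline
lower bound & $n$ & $n$ & $n$ & $n$\\
upper bound~\cite{Bra05} & $n^{5/3}$ & $n^{7/4}$ & $n^{13/5}$ & $n^{8/3}$\\
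upper bound* & $n\log^2n$ & $n\log^{20}n$ & $n\log^{30}n$ & $n\log^{42}n$
\end{tabular}
\caption{Bounds for $t_d(n)$, up to constant factors. The starred row is proved in this paper.}
\label{tab:bounds}
\end{table}

We show that the lower bound has the correct exponent. No special construction is needed for this, since almost every point set is a witness.

\begin{theorem}
\label{thm:random}
Let $S$ consist of $n$ points chosen independently and uniformly from $[0,1]^d$. With probability tending to $1$ as $n\to\infty$, every triangulation of $S$ has $O(n\log^{d^2+d}n)$ simplices. Hence
\[
\Omega(n)\ \le\ t_d(n)\ \le\ O\bigl(n\log^{d^2+d}n\bigr).
\]
\end{theorem}

The proof is given in Section~\ref{sec:chains}. For comparison, Dwyer~\cite{Dwy91} showed that one particular triangulation of random points in a ball, the Delaunay triangulation, has linear expected size. Theorem~\ref{thm:random} applies to all triangulations simultaneously, and therefore it also controls all liftings of $S$ and the number of its triangulations.

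\begin{corollary}
With probability tending to $1$, the set $S$ from Theorem~\ref{thm:random} has the following two properties.
\begin{itemize}
\item For every function $\omega\colon S\to\mathbb{R}$, the polytope $\conv\{(p,\omega(p)):p\in S\}$ in $\mathbb{R}^{d+1}$ has $O(n\log^{d^2+d}n)$ faces of dimension~$d$.
\item The number of triangulations of $S$ is at most $\exp(O(n\log^{d^2+d+1}n))$.
\end{itemize}
\end{corollary}

\begin{proof}
By general position, no $d$-dimensional face of the polytope is vertical. The lower faces project to a subdivision of $\conv(S)$, which can be refined to a triangulation of~$S$, and the same holds for the upper faces. This gives the first property. For the second, a triangulation is a list of $O(n\log^{d^2+d}n)$ simplices, with at most $n^{d+1}$ choices for each entry.
\end{proof}

\section{Interior-Disjoint Holes in Space}
\label{sec:holes}

In the plane, every family of interior-disjoint holes is compatible with some triangulation. This fails in $\mathbb{R}^3$, so a bound on triangulations does not by itself limit the size of such families. Our second result does, and it also lowers the logarithmic factor.

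\begin{theorem}
\label{thm:space}
For every $n\ge4$ there is a set of $n$ points in general position in $\mathbb{R}^3$ that spans at most $12\,n\lceil\log_2n\rceil^2$ pairwise interior-disjoint tetrahedra. In particular, $t_3(n)=O(n\log^2n)$.
\end{theorem}

The proof is given in Section~\ref{sec:binary}. Let $G_k(n)$ be the largest number of pairwise interior-disjoint $k$-holes that is guaranteed in every set of $n$ points in general position in~$\mathbb{R}^3$.

\begin{corollary}
We have $G_k(n)=O(n\log^2n)$ for all $k\ge4$, and $G_k(n)=\Omega(n)$ for $4\le k\le7$.
\end{corollary}

\begin{proof}
For the upper bound, select four points from each hole and apply Theorem~\ref{thm:space}. For the lower bound, cut the set by parallel planes into blocks of a sufficiently large constant size. Each block contains a 7-hole~\cite{Val92}, and hence a $k$-hole.
\end{proof}

\section{Chains of Tiny Simplices}
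\label{sec:chains}

This section contains the proof of Theorem~\ref{thm:random}. As in the argument of Brass, the starting point is that at most $1/v$ simplices of a triangulation in the unit cube have volume larger than~$v$. The difficulty lies with the remaining simplices, and random points span a great many of those. We show that, inside a triangulation, they can only occur in small groups.

\subsection{Wide Facets and Chains}

Fix a real number $v>0$ and an integer $s>d+1$, and put $M:=\binom{s}{d}$. We write $|f|$ for the $(d-1)$-dimensional volume of a $(d-1)$-simplex~$f$.
\begin{itemize}
\item A $d$-simplex is \emph{tiny} if its volume is at most~$v$.
\item A facet $f$ of a $d$-simplex $\sigma$ is \emph{wide for $\sigma$} if $|g|\le M|f|$ holds for every facet $g$ of~$\sigma$.
\item A \emph{chain} is a sequence $p_1,\ldots,p_s$ of distinct points such that, for each $i>d+1$, there is a $d$-element set $F\subseteq\{p_1,\ldots,p_{i-1}\}$ for which $\conv(F\cup\{p_i\})$ is a tiny simplex and $\conv(F)$ is wide for it.
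\end{itemize}
The points that form a tiny simplex with a given facet fill an unbounded slab. The purpose of wideness is to cut this slab down to a region whose volume is bounded independently of the facet.

\begin{lemma}
\label{lem:region}
Let $f$ be a $(d-1)$-simplex. The set of points $x$ such that $\conv(f\cup\{x\})$ is a tiny simplex for which $f$ is wide has volume at most $2^d\,d!\,M^{d-1}v$.
\end{lemma}

\begin{proof}
Let $x$ be such a point, let $x'$ be its orthogonal projection to the hyperplane of $f$, and let $\lambda_1,\ldots,\lambda_d$ be the barycentric coordinates of $x'$ with respect to~$f$. Replacing the $i$-th vertex of $f$ by $x$ gives a facet of $\conv(f\cup\{x\})$ whose projection has volume $|\lambda_i|\,|f|$. Projections do not increase volume, so $|\lambda_i|\le M$. These inequalities for $i=1,\ldots,d-1$ confine $x'$ to a parallelepiped of volume $(2M)^{d-1}(d-1)!\,|f|$. Since the simplex is tiny, the distance from $x$ to $x'$ is at most $dv/|f|$. Thus $x$ lies in a prism of volume
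\[
(2M)^{d-1}(d-1)!\,|f|\cdot\frac{2dv}{|f|}=2^d\,d!\,M^{d-1}v.\qedhere
\]
\end{proof}

\subsection{Large Triangulations Contain Chains}

Let $W$ be a set of $d$-simplices of a triangulation. A \emph{facet of $W$} is a facet of one of its members. It is a \emph{boundary facet of $W$} if it belongs to exactly one member.

\begin{lemma}
\label{lem:boundary}
For every facet $f$ of $W$, the volumes of the boundary facets of $W$ add up to at least~$|f|$.
\end{lemma}

\begin{proof}
Let $U$ be the union of the members of $W$, and consider the lines that meet $f$ orthogonally. Almost every such line avoids all faces of dimension at most $d-2$. The last point of $U$ on such a line lies in the relative interior of a facet $g$ of~$W$. If $g$ belonged to two members of $W$, this point would be interior to~$U$. So $g$ is a boundary facet. Hence the orthogonal projections of the boundary facets cover $f$ up to a null set.
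\end{proof}

The next lemma is the core of the proof. It involves no randomness.

\begin{lemma}
\label{lem:chain}
Let $S\subseteq[0,1]^d$ be in general position, and let $b$ be the number of facets of $\conv(S)$. If $S$ contains no chain, then every triangulation $\mathcal{T}$ of $S$ satisfies
\[
|\mathcal{T}|\le M\Bigl(\frac1v+b\Bigr).
\]
\end{lemma}

\begin{proof}
Define a directed graph on $\mathcal{T}$, with an arc from $\tau$ to $\sigma$ whenever these two simplices share a facet that is wide for~$\sigma$. Call a simplex a \emph{root} if it is not tiny or if one of its facets is a facet of $\conv(S)$. There are at most $1/v+b$ roots. For $\tau\in\mathcal{T}$, let $R(\tau)$ consist of $\tau$ and of all simplices that can be reached from $\tau$ by a directed path on which every simplex after the first is tiny. The lemma follows from two claims.

\smallskip
\emph{Claim 1: Each set $R(\tau)$ has at most $M$ facets and at most $M$ members.}

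List the members of $R(\tau)$, beginning with $\tau$, so that each later one receives an arc from an earlier one. Then list their vertices in the order of first appearance. The first $d+1$ are the vertices of~$\tau$. Every further vertex is the apex of a tiny simplex over a wide facet whose vertices have already appeared. If there were at least $s$ vertices, the first $s$ of them would form a chain. So there are fewer than $s$ vertices, and at most $\binom sd=M$ facets. Each member has $d+1$ facets and each facet lies in at most two members, so $|R(\tau)|\le M$.

\smallskip
\emph{Claim 2: Every $\sigma\in\mathcal{T}$ lies in $R(\tau)$ for some root~$\tau$.}

The strongly connected components of a directed graph form an acyclic graph. So there is a component $W$ from which $\sigma$ can be reached and which no arc enters from outside. We show that $W$ contains a root.

Suppose that it does not. Then all members of $W$ are tiny, so $W\subseteq R(\tau)$ for any $\tau\in W$. By Claim~1, $W$ has at most $M$ facets. Let $f$ be one of maximum volume. By Lemma~\ref{lem:boundary}, some boundary facet $g$ of $W$ satisfies $|g|\ge|f|/M$. By the choice of $f$, the facet $g$ is wide for the unique member $\rho$ of $W$ that contains it. As $\rho$ is not a root, $g$ is also a facet of a second simplex $\rho'\in\mathcal{T}$, and $\rho'\notin W$. The arc from $\rho'$ to $\rho$ enters $W$, which is a contradiction.

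Hence there is a directed path from a root to~$\sigma$. Let $\tau$ be the last root on this path. All simplices after $\tau$ are tiny, and therefore $\sigma\in R(\tau)$.
\end{proof}

\subsection{Random Points Contain No Chain}

It remains to choose the parameters so that chains are unlikely. We use a first moment count of the kind that is standard in percolation theory.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
The set $S$ is in general position with probability~$1$. Put
\[
s:=d+1+\lceil(d+2)\log_2n\rceil,\qquad M=\binom sd,\qquad v:=\frac{1}{2^{d+1}\,d!\,M^d\,n}.
\]
Fix a sequence of $s$ distinct indices from $\{1,\ldots,n\}$ and reveal the corresponding random points $p_1,\ldots,p_s$ one at a time. For $i>d+1$, the points $p_1,\ldots,p_{i-1}$ have at most $M$ subsets of size~$d$. By Lemma~\ref{lem:region}, the conditional probability that $p_i$ meets the requirement in the definition of a chain is at most
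\[
M\cdot2^d\,d!\,M^{d-1}v=\frac1{2n}.
\]
There are at most $n^s$ sequences of indices. So $S$ contains a chain with probability at most
\[
n^s(2n)^{-(s-d-1)}=n^{d+1}\,2^{-(s-d-1)}\le\frac1n.
\]

Next we bound the number $b$ of facets of $\conv(S)$. If each of the $2^d$ open orthants with apex $p$ contains a point of $S$, then $p$ is not a vertex of $\conv(S)$. Almost surely, no two points agree in a coordinate, so every vertex is maximal in one of the $2^d$ coordinatewise orders given by these orthants. The expected number of maximal points in such an order is $O(\log^{d-1}n)$, as shown by Bentley, Kung, Schkolnick, and Thompson~\cite{BKST78}. By Markov's inequality, $\conv(S)$ has at most $n^{1/d}$ vertices with probability tending to~$1$, and in that case $b\le n$.

With probability tending to $1$, Lemma~\ref{lem:chain} thus yields
\[
|\mathcal{T}|\le M\bigl(2^{d+1}\,d!\,M^d+1\bigr)n
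\]
for every triangulation $\mathcal{T}$ of~$S$. Since $M=O(\log^dn)$, this is $O(n\log^{d^2+d}n)$. The lower bound on $t_d(n)$ is the one quoted in Section~\ref{sec:triang}.
\end{proof}

\section{A Binary Construction}
\label{sec:binary}

We turn to the proof of Theorem~\ref{thm:space}. As in the sets of Horton~\cite{Hor83} and Valtr~\cite{Val92}, the points are labeled by integers, and residue classes are moved apart at rapidly decreasing scales. At each scale the set looks like a bundle of vertical lines. We show that, at any given height, only few pairs of these lines can be joined by tetrahedra.

\subsection{The Point Set}

Let $m:=\lceil\log_2n\rceil$ and let $\varepsilon>0$ be sufficiently small in terms of~$n$. In this section, asymptotic notation refers to $\varepsilon\to0$ with $n$ fixed. Write each label $t\in\{0,\ldots,n-1\}$ in binary as $t=\sum_{i<m}\beta_i(t)2^i$. With the pairwise linearly independent vectors $v_i:=(1,i)\in\mathbb{R}^2$, put
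\[
w_j(t):=\sum_{0\le i<j}\beta_i(t)\,\varepsilon^iv_i\qquad(0\le j\le m).
\]
Our set consists of the points
\[
p_t:=(w(t),t)\in\mathbb{R}^2\times\mathbb{R},\qquad\text{where }\ \|w(t)-w_m(t)\|\le\varepsilon^m,
\]
and where the vectors $w(t)$ are chosen so that no four points are coplanar. This is possible because the orientation determinant of four points with distinct heights is a nonzero polynomial in their horizontal coordinates. We identify points with their labels.

A \emph{$j$-class} is a residue class modulo~$2^j$. For $j<m$ it splits into two $(j+1)$-classes, its \emph{halves}, according to the digit~$\beta_j$. The function $w_j$ is constant on each $j$-class $C$, and we denote its value by~$w_C$. For $j<m$ and $t\in C$ we have
\begin{equation}
\label{eq:inside}
w(t)=w_C+\beta_j(t)\,\varepsilon^jv_j+O(\varepsilon^{j+1}).
\end{equation}
If $C$ and $D$ are distinct $j$-classes and $i<j$ is the lowest position in which their digits differ, then
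\begin{equation}
\label{eq:between}
w_D-w_C=\pm\varepsilon^i\bigl(v_i+O(\varepsilon)\bigr).
\end{equation}
From now on, $\mathcal{T}$ is a family of pairwise interior-disjoint tetrahedra spanned by the points. The two geometric lemmas below concern only finitely many choices of labels, so one value of $\varepsilon$ works for all families~$\mathcal{T}$.

\subsection{Stacks of Tetrahedra}

The \emph{level} of a tetrahedron is the largest $j$ such that its vertices lie in at most two $j$-classes. We have $1\le j\le m-1$. By maximality, the vertices occupy exactly two $j$-classes, and three or four of their halves. The set of occupied halves is the \emph{footprint} of the tetrahedron.

\begin{lemma}
\label{lem:stack}
The tetrahedra of $\mathcal{T}$ with a given footprint can be ordered as $\sigma_1,\ldots,\sigma_r$ such that the following holds. If $k<l$, and a vertex $a$ of $\sigma_k$ lies in the same half as a vertex $a'$ of $\sigma_l$, then $a\le a'$.
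\end{lemma}

\begin{proof}
Let $j$ be the level and let $C,D$ be the two $j$-classes. Use horizontal coordinates with origin $w_C$ and basis $w_D-w_C$, $\varepsilon^jv_j$. By~\eqref{eq:between}, both basis vectors have length $\Omega(\varepsilon^j)$, and their angle stays away from $0$ and~$\pi$. So by~\eqref{eq:inside}, the horizontal positions of the points in the four halves converge to the four corners of the unit square, one corner for each half. The heights do not depend on~$\varepsilon$.

Suppose that two tetrahedra with the given footprint are interior-disjoint for arbitrarily small values of~$\varepsilon$. For each such value, a plane separates them weakly. By compactness, some plane weakly separates their limits. Both limits project onto the same triangle or square, so this plane is not vertical. Hence one limit lies on or below the plane and the other on or above it. Over every corner, the vertices of the first are then at most as high as those of the second.

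Thus, for small $\varepsilon$, any two tetrahedra of $\mathcal{T}$ with this footprint are comparable in the required sense. To order all of them, assign to each tetrahedron the sum, over the halves of the footprint, of its smallest and its largest label in that half. Of two distinct comparable tetrahedra, the lower one has the strictly smaller sum, so we can sort by this sum.
\end{proof}

\subsection{Links Between Classes}

Fix a height $h\in H:=\{\frac12,\frac32,\ldots,n-\frac32\}$. An ordered pair $(C,D)$ of distinct $j$-classes is a \emph{link at height $h$} if some tetrahedron of $\mathcal{T}$ has a vertex in $D$ and two vertices $a,a'\in C$ with $a<h<a'$. For $j<m$, the link is \emph{forked} if for each of the two halves of $C$ there is such a tetrahedron with both $a$ and $a'$ in that half.

\begin{lemma}
\label{lem:fork}
For every $h\in H$, every $j<m$, and every $j$-class $C$, at most two links $(C,D)$ at height $h$ are forked.
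\end{lemma}

\begin{proof}
By~\eqref{eq:between}, every vector $u=w_D-w_C$ with $D\ne C$ satisfies $|\det(v_j,u)|=\Theta(\|u\|)$. If there are three forked links, then for two of them, say $(C,D_1)$ and $(C,D_2)$, the vectors $u_1:=w_{D_1}-w_C$ and $u_2:=w_{D_2}-w_C$ give determinants of the same sign. We show that two of the corresponding tetrahedra overlap.

Let $i$ be the lowest position in which the digits of $C,D_1,D_2$ do not all agree. Two of these classes agree in position $i$ and first differ in a position $k$ with $i<k<j$. Applying~\eqref{eq:between} to the sides of the triangle $w_C,w_{D_1},w_{D_2}$ gives
\[
|\det(u_1,u_2)|=\Theta(\varepsilon^{i+k})\qquad\text{and}\qquad\|u_1\|,\|u_2\|=O(\varepsilon^i).
\]
By Cramer's rule, $\varepsilon^jv_j=\lambda_1u_1-\lambda_2u_2$ with
\[
\lambda_1=\frac{\det(\varepsilon^jv_j,u_2)}{\det(u_1,u_2)},\qquad
\lambda_2=\frac{\det(\varepsilon^jv_j,u_1)}{\det(u_1,u_2)}.
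\]
Both numbers are $O(\varepsilon^{j-k})$, so they tend to~$0$. They have the same sign, and after exchanging $D_1$ and $D_2$ if necessary, both are positive.

Use horizontal coordinates with origin $w_C$ and basis $\lambda_1u_1,\lambda_2u_2$. The coordinates of a vector $y$ in this basis are
\[
\frac{\det(y,u_2)}{\det(\varepsilon^jv_j,u_2)}\qquad\text{and}\qquad-\frac{\det(y,u_1)}{\det(\varepsilon^jv_j,u_1)},
\]
and both are $O(\|y\|/\varepsilon^j)$. Hence, by~\eqref{eq:inside}, the horizontal positions are
\begin{align*}
(0,0)+O(\varepsilon)&\quad\text{for the points of $C$ with $\beta_j=0$,}\\
(1,-1)+O(\varepsilon)&\quad\text{for the points of $C$ with $\beta_j=1$,}\\
(1/\lambda_1,0)+O(1)&\quad\text{for the points of $D_1$,}\\
(0,1/\lambda_2)+O(1)&\quad\text{for the points of $D_2$.}
\end{align*}

Since $(C,D_1)$ is forked, some tetrahedron of $\mathcal{T}$ has a face $\Delta_1$ with a vertex $b_1\in D_1$ and vertices $a_1<h<a_1'$ in the half $\beta_j=0$ of~$C$. Likewise, some tetrahedron has a face $\Delta_2$ with a vertex $b_2\in D_2$ and vertices $a_2<h<a_2'$ in the half $\beta_j=1$ of~$C$. For $r=1,2$, the relative interior of $\Delta_r$ consists of the points
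\[
p_{a_r}+\alpha_r\,(p_{a_r'}-p_{a_r})+\xi_r\,\lambda_r(p_{b_r}-p_{a_r})
\quad\text{with}\quad\alpha_r,\xi_r>0,\ \ \alpha_r+\lambda_r\xi_r<1.
\]
As $\varepsilon\to0$, the vector $p_{a_r'}-p_{a_r}$ tends to $(0,0,a_r'-a_r)$. The vector $\lambda_r(p_{b_r}-p_{a_r})$ tends to $(1,0,0)$ for $r=1$ and to $(0,1,0)$ for $r=2$. In the limit, the two parametrized planes are transversal, and both pass through $(1,0,h)$, at the parameters
\[
\alpha_r=\frac{h-a_r}{a_r'-a_r}\in(0,1),\qquad\xi_r=1.
\]
A transversal intersection persists under small perturbations. So for small $\varepsilon$ the triangles $\Delta_1$ and $\Delta_2$ lie in non-parallel planes and share a point that is relatively interior to both.

Two faces of one tetrahedron cannot meet in this way, so the two tetrahedra are distinct. Near the common point they coincide with two half-spaces whose boundary planes are not parallel. Their interiors therefore intersect, contrary to the choice of~$\mathcal{T}$.
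\end{proof}

\begin{lemma}
\label{lem:links}
For $h\in H$ and $0\le j\le m$, the number $N_j$ of links between $j$-classes at height $h$ is at most $3j\,2^j$.
\end{lemma}

\begin{proof}
We have $N_0=0$. A link between $(j+1)$-classes either joins the two halves of one $j$-class, or it goes from a half of $C$ to a half of $D$ for a link $(C,D)$ between $j$-classes. There are at most $2\cdot2^j$ links of the first kind. A link $(C,D)$ gives rise to at most four links of the second kind if it is forked, and to at most two otherwise. By Lemma~\ref{lem:fork}, at most $2\cdot2^j$ links are forked. Therefore
\[
N_{j+1}\le2\cdot2^j+2N_j+2\cdot2\cdot2^j=2N_j+3\cdot2^{j+1},
\]
and the bound follows by induction.
\end{proof}

\subsection{Counting the Tetrahedra}

\begin{proof}[Proof of Theorem~\ref{thm:space}]
Fix a level $j$ with $1\le j\le m-1$. A \emph{flag} is a pair $(a,D)$ of a point $a$ and a $j$-class $D\not\ni a$ such that some tetrahedron of $\mathcal{T}$ has the vertex $a$, a second vertex $a'$ in the $j$-class of $a$, and a vertex in~$D$.

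We first count the flags. Let $(a,D)$ be a flag and let $C$ be the $j$-class of~$a$. Since $|a-a'|\ge2^j$, the pair $(C,D)$ is a link at no fewer than $2^j$ heights $h\in H$ with $|h-a|<2^j$. Conversely, for given $h$ and $C$, at most two points $a\in C$ satisfy $|h-a|<2^j$. By Lemma~\ref{lem:links}, the number of flags is at most
\[
\frac{2\cdot|H|\cdot3j\,2^j}{2^j}\le6jn.
\]

Now consider a footprint of level $j$, and order its tetrahedra $\sigma_1,\ldots,\sigma_r$ as in Lemma~\ref{lem:stack}. We claim that each $\sigma_l$ has a vertex $a$ which belongs to none of $\sigma_1,\ldots,\sigma_{l-1}$ and which shares its $j$-class with another vertex of~$\sigma_l$.
\begin{itemize}
\item If the footprint has three halves, then $\sigma_l$ has two vertices in one of them. The higher of the two lies strictly above all vertices of earlier tetrahedra in that half, and we take it as~$a$.
\item If the footprint has four halves, then $\sigma_l$ has one vertex in each, so every vertex shares its $j$-class with another. For $l=1$ we take any vertex. For $l>1$ we take a vertex that does not belong to $\sigma_{l-1}$. It lies strictly above the vertex of $\sigma_{l-1}$ in its half, and hence above those of all earlier tetrahedra.
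\end{itemize}
Charge $\sigma_l$ to the flag $(a,D)$, where $D$ is the other $j$-class occupied by~$\sigma_l$. Each flag is charged at most once per footprint. A flag $(a,D)$ determines both $j$-classes, and only four footprints on these two classes include the half containing~$a$. So at most $24jn$ tetrahedra of $\mathcal{T}$ have level~$j$, and
\[
|\mathcal{T}|\le\sum_{j=1}^{m-1}24jn\le12\,n\,m^2.\qedhere
\]
\end{proof}

\section{Final Remarks}
\label{sec:final}

\paragraph{Linear or Superlinear:}
Our results determine the exponent of $t_d(n)$, but they do not decide whether $t_d(n)=O(n)$. We have not tried to optimize the power of the logarithm in Theorem~\ref{thm:random}. The logarithm enters only through the length $s$ of the forbidden chains, and random points are a natural candidate for a linear bound.

\paragraph{Colored Point Sets:}
Suppose that $n$ points are colored with $k$ colors and that the largest color class has $r$ points. If $t_d(r)>(k-1)r$, then some simplex in a triangulation of this class contains no point of another color, and so it is a monochromatic hole. Monochromatic holes for up to $d+1$ colors were found along these lines in~\cite{AFHHU14}. Our theorems limit what the inequality can give for many colors. It requires $r\ge\exp(\Omega(k^{1/(d^2+d)}))$, and in $\mathbb{R}^3$ even $r\ge2^{\Omega(\sqrt k)}$.

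\paragraph{Interior-disjoint Holes in Higher Dimensions:}
The proof of Lemma~\ref{lem:chain} needs a second simplex behind every interior facet, so it does not apply to arbitrary families of interior-disjoint simplices. For $d\ge4$, we do not know whether there are $n$ points in general position in $\mathbb{R}^d$ for which every such family has size $n^{1+o(1)}$.

\end{document}
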